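\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\newtheorem{prop}{\textbf{Proposition}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rec}{\mathrm{rec}}
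\newcommand{\WD}{\mathrm{WD}}
\newcommand{\unr}{\mathrm{unr}}
\newcommand{\la}{\mathrm{la}}
\newcommand{\tri}{\mathrm{tri}}

\title{{\bf On weakly regular Galois representations and Siegel modular forms of low weight}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The automorphy theorems of Barnet-Lamb, Gee, Geraghty and Taylor concern polarized Galois representations with distinct Hodge-Tate weights. We extend them to strongly irreducible representations whose weights may occur twice, in any dimension, and with no ordinarity assumption. It follows that every odd, polarized, strongly irreducible compatible system with Hodge numbers at most two is potentially automorphic. The automorphic representations we produce are compatible with the local Langlands correspondence away from the coefficient prime, monodromy included. As a consequence, Sorensen's local-global compatibility theorem for genus two Siegel modular forms extends to weight $(k,2)$, for forms which are not lifts and a density one set of coefficient primes. We also obtain the Hasse-Weil conjecture for abelian varieties of $\GSp(4)$-type over totally real fields.
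\footnote{{\it Keywords}: Galois representations, irregular weight, Siegel modular forms, monodromy}
\end{abstract}

\section{Introduction}

A genus two Siegel eigenform of weight $(k_1,k_2)$, with $k_1\geq k_2\geq 2$, gives rise to a four-dimensional $p$-adic Galois representation whose Sen weights are
$$
0,\qquad k_2-2,\qquad k_1-1,\qquad k_1+k_2-3.
$$
When $k_2\geq 3$ these are distinct. In that range, and over any totally real field, Sorensen [Sor] transferred the form to $\GL(4)$ over CM extensions, and proved that its Galois representation is compatible with the local Langlands correspondence, monodromy included. His auxiliary hypotheses were removed in [Mok1]. In the opposite direction, [BLGGT] shows that a large class of polarized Galois representations with distinct Hodge-Tate weights are potentially automorphic. Both theories stop when two weights collide, as they do for abelian surfaces. The forms then live in the coherent cohomology of Shimura varieties, and no longer in their Betti cohomology. In this paper we treat these weights in any rank.

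\medskip

\noindent Let $F$ be a CM or totally real field, with absolute Galois group $\Gamma_F$, and fix $\iota:\bar\Q_p\simeq\C$. We use the conventions of [BLGGT]. In particular, the cyclotomic character $\epsilon$ has Hodge-Tate weight $-1$, and the terms {\it polarized}, {\it totally odd} and {\it potentially diagonalizable} are those of sections 2.1 and 1.4 there. For $F$ totally real, a totally odd polarized representation is either symplectic with totally odd multiplier, or orthogonal with totally even multiplier. Crystalline representations which are ordinary, or in the Fontaine-Laffaille range, are potentially diagonalizable [BLGGT, Lemma 1.4.3].

Let $\rho:\Gamma_F\to\GL_n(\bar\Q_p)$ be geometric. We call it {\it weakly regular} if, for each embedding of $F$, no Hodge-Tate weight occurs more than twice. These are the weights allowed by the coherent cohomology of unitary Shimura varieties [FP]. We call $\rho$ {\it strongly irreducible} if it is irreducible on every open subgroup. Finally, we call $\rho$ {\it automorphic} if there is a cuspidal representation $\Pi$ of $\GL_n(\A_F)$, whose infinitesimal character corresponds to the Hodge-Tate weights of $\rho$, such that
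\begin{equation}\label{lgc}
\iota\WD(\rho|_{W_{F_v}})^{F-ss}\simeq\rec(\Pi_v\otimes|\det|^{\frac{1-n}{2}})
\end{equation}
for {\it every} finite place $v\nmid p$. The conjectures of Langlands and Fontaine-Mazur predict:

\medskip

\noindent {\bf Conjecture.} {\it An irreducible, geometric, weakly regular, totally odd polarized representation of $\Gamma_F$ is automorphic.}

\medskip

\noindent As in [ACC], we say that $\bar\rho$ is {\it decomposed generic} if some prime $\ell\neq p$ splits completely in $F$, and at each place above $\ell$ the representation $\bar\rho$ is unramified, with Frobenius eigenvalues satisfying $\alpha_i\neq\ell\alpha_j$ for $i\neq j$. There are then infinitely many such $\ell$. Our main result is:

\medskip

\noindent {\bf Theorem A.} {\it Suppose $p\geq 2(n+1)$ and $\zeta_p\notin F$. Let $(\rho,\mu)$ be an $n$-dimensional, geometric, totally odd polarized representation of $\Gamma_F$ such that:
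\begin{enumerate}
\item $\rho$ is strongly irreducible.
\item $\rho$ is weakly regular, and potentially diagonalizable at each $v|p$.
\item $\bar\rho|_{\Gamma_{F(\zeta_p)}}$ is irreducible, and $\bar\rho$ is decomposed generic.
\item $(\bar\rho,\bar\mu)$ is ordinarily or potentially diagonalizably automorphic, in some regular weight. It is enough that this holds over a solvable CM extension $F_1$ of $F$, such that $\zeta_p\notin F_1$ and $\bar\rho|_{\Gamma_{F_1(\zeta_p)}}$ is irreducible.
\end{enumerate}
Then $\rho$ is automorphic.}

\medskip

\noindent In regular weight this is Theorem 4.2.1 of [BLGGT], which needs neither strong irreducibility nor genericity. Since condition 4 refers only to regular weights, it can be checked potentially by known methods. This leads to:

\medskip

\noindent {\bf Theorem B.} {\it Let $\mathcal R=\{r_\lambda\}$ be a weakly compatible system of representations of $\Gamma_F$, which is totally odd polarized and weakly regular. Suppose that for a set of primes $p$ of positive density, $r_\lambda$ is strongly irreducible for some $\lambda|p$. Then there is a finite Galois CM extension $F'/F$, and a $\lambda$, such that $r_\lambda|_{\Gamma_{F''}}$ is automorphic for every intermediate field $F''$ with $F'/F''$ solvable. One $F'$ serves for any finite number of such systems. In particular, the partial $L$-function of $\mathcal R$ has meromorphic continuation to $\C$.}

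\medskip

\noindent It is essential here that Theorem A has no ordinarity hypothesis, since a compatible system is rarely known to have an ordinary prime. Next, we return to the question studied in [Sor], in the weight left out there.

\medskip

\noindent {\bf Theorem C.} {\it Let $\pi$ be the cuspidal representation of $\GSp_4(\A_\Q)$ attached to a Siegel eigenform of weight $(k,2)$. Assume $\pi$ is not CAP, endoscopic, an automorphic induction, or a symmetric cube lift. Then for a set of primes $p$ of density one, and for {\bf all} primes $\ell\neq p$, the Galois representation $\rho_{\pi,\iota}$ satisfies
$$
\iota\WD(\rho_{\pi,\iota}|_{W_{\Q_\ell}})^{F-ss}\simeq\rec_{\mathrm{GT}}(\pi_\ell\otimes|c|^{-\frac32})
$$
as four-dimensional Weil-Deligne representations.}

\medskip

\noindent Here $\rec_{\mathrm{GT}}$ is the correspondence of Gan and Takeda, and $c$ is the similitude character. The statement was known up to semisimplification [Mok1]. It implies that $\rho_{\pi,\iota}$ and $\pi$ have the same conductor away from $p$. In particular, monodromy has rank at most one when $\pi_\ell$ is para-spherical. This is the weight two analogue of the conjecture of Skinner and Urban treated in [Sor].

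\medskip

\noindent We record some special cases of Theorem B.

\medskip

\noindent {\bf Corollary D.} {\it
\begin{enumerate}
\item Let $A$ be an abelian variety over a totally real field $F$, such that $\End^0(A)=\End^0(A_{\bar F})$ is a totally real field of degree $\frac12\dim A$. Then $L(A,s)$ has meromorphic continuation, and satisfies the expected functional equation.
\item Let $f,g$ be non-CM newforms of weights at least two, which are not twists of each other. Then $\Sym^m\rho_f\otimes\rho_g$ is potentially automorphic for every $m$. For any two such pairs, $L(s,\Sym^mf\times g\times\Sym^{m'}f'\times g')$ has meromorphic continuation.
\item Let $\pi$ be as in Theorem C, but of weight $k_1\geq k_2\geq3$. Then $\Sym^2\rho_\pi$ is potentially automorphic, and so is $\Sym^3\rho_\pi$ if $k_1\neq 2k_2-3$.
\end{enumerate}}

\noindent Automorphy in irregular weight began with weight one forms, in the work of Buzzard-Taylor [BT] and later Calegari-Geraghty [CG]. Boxer, Calegari, Gee and Pilloni proved that abelian surfaces over totally real fields are potentially modular [BCGP1], by patching coherent cohomology at ordinary primes. Pan [Pan] discovered that the Sen operator on completed cohomology detects classical forms of weight one. This idea was extended to ordinary Siegel forms of weight two over $\Q$ in [BCGP2], and to Hilbert modular forms of parallel weight by Jiang [Ji]. To our knowledge, the lifting theorems in the literature for irregular weight and $n>2$ are confined to small rank and ordinary primes.

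\medskip

\noindent Our proof also starts from Pan's idea, in the form given to it by Rodr\'iguez Camargo [RC]. The Levi subgroup $M$ of the Hodge cocharacter has a ring of infinitesimal characters $Z_M$, and this ring acts on locally analytic completed cohomology. We cut out a finite-dimensional $Z_M$-module, and attach to it the homology $\D$ of a Dirac operator. There are then three steps.

\begin{itemize}
\item If $\rho$ does not occur in coherent cohomology, then $\D=0$. This comes from Soergel's description of category $\OO$. It involves no bounds on slopes, and no vanishing theorem for coherent cohomology.
\item The action of $Z_M$ can be read off from the Sen operators of the deformations of $\rho$. For this we show that the cohomology is a tensor product of the expected Galois representation with a multiplicity module. Jiang and Pan [JP] proved a result of this kind for Hilbert modular varieties, by another method.
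\item Described in this way, $\D$ is a coherent sheaf on a patched eigenvariety. It is a Koszul homology group near a general crystalline point, where it is visibly nonzero. Its support is closed, so it is nonzero at $\rho$.
\end{itemize}

\noindent Section 2 contains the algebra, and section 3 the facts we need on Shimura varieties. The last step above is carried out in section 4, and the first two in section 5. In section 6 we descend to the base field, by an automorphic analogue of the patching lemma of [Sor], and derive the applications. We use Mok's classification for quasi-split unitary groups [Mok2]; the inputs it assumed are supplied by [AGIKMS] and [HD].

\section{Dirac homology and category $\OO$}

Throughout, $C$ is the completion of $\bar\Q_p$. Let $\g=\mathfrak{gl}_n(C)^d$, with upper triangular Borel subalgebra $\mathfrak b$ and Weyl group $W=S_n^d$. Let $\varrho$ be the weight $(0,-1,\ldots,1-n)$ in each factor. We identify the center $Z(\g)$ of the enveloping algebra with $C[y]^W$, where $y$ is a set of $N=nd$ variables, so that it acts on the Verma module $M(\lambda)$ by evaluation at $y=-(\lambda+\varrho)$. The trivial representation corresponds to $y_0=-\varrho$.

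\subsection{Dirac homology}

We put
$$
\cS=C[[x_1,\ldots,x_N]],\qquad Q=x_1^2+\cdots+x_N^2.
$$
If $\theta\in C^N$ has trivial stabilizer in a subgroup $W'$ of $W$, the substitution $x=y-\theta$ identifies $\cS$ with the completion of $C[y]^{W'}$ at $\theta$.

Let $\mathrm{Cl}$ be the Clifford algebra on anticommuting generators $\gamma_1,\ldots,\gamma_N$ of square one. If $X$ is an $\cS/Q$-module, the operator $\Delta=\sum x_i\gamma_i$ on $X\otimes\mathrm{Cl}$ has square zero. It is a matrix factorization of $Q$ in the sense of [Eis]. We define
$$
\D(X)\overset{\text{df}}{=}\ker\Delta/\operatorname{im}\Delta.
$$
This is unchanged by an orthogonal change of variables. It commutes with direct sums, and with duality for finite-dimensional $X$. A short exact sequence gives a periodic long exact sequence. In particular, if $\D$ kills two of the three terms, it kills the third.

\begin{lem}\label{dirac}
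\begin{enumerate}
\item Let $s\in W$ be a reflection, and let $X'$ be a module over $\cS^s/Q$. Then $\D(\cS\otimes_{\cS^s}X')=0$.
\item Let $X=(C^2)^{\otimes e}\otimes X_0$, where $X_0$ has commuting endomorphisms $s_1,\ldots,s_e$ with $X_0\neq\sum s_jX_0$. Let $n_j$ be the matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ acting on the $j$th factor. Suppose that, in some orthonormal coordinates, $x_j$ acts as $n_j\otimes s_j$ for $j\leq e$, and as zero for $j>e$. Then $\D(X)\neq0$.
\end{enumerate}
\end{lem}

\noindent $Proof$. For part 1, choose orthonormal coordinates such that $s$ changes the sign of $x_1$ and fixes the others. The module is $X'\oplus x_1X'$. The map $\partial(a+x_1b)=b$ commutes with $x_2,\ldots,x_N$, and $\partial x_1+x_1\partial=1$. Hence $\partial\gamma_1$ is a contracting homotopy for $\Delta$.

In part 2, $\Delta=\sum s_j\eta_j$, where the $\eta_j=n_j\gamma_j$ anticommute and have square zero. The space $(C^2)^{\otimes e}\otimes\mathrm{Cl}$ is free over the exterior algebra on the $\eta_j$, with generating space $\binom01^{\otimes e}\otimes\mathrm{Cl}$. So $X\otimes\mathrm{Cl}$ is a sum of copies of the Koszul complex of $s_1,\ldots,s_e$ on $X_0$, and one of its homology groups is $X_0/\sum s_jX_0$. $\square$

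\subsection{The antidominant projective}

Let $\OO_0$ be the principal block of category $\OO$, and let $P$ be the projective cover of the antidominant simple module. Then $Z(\g)$ acts on $P$ through its completion $\cS$ at $y_0$. We need two results of Soergel [Soe], namely the Endomorphismensatz and Theorem 10. The first says that $\End(P)$ is the quotient of $\cS$ by the $W$-invariants of positive degree. In particular $Q$ kills $P$. The second says that
$$
\Hom(P,\vartheta_sM)\simeq\cS\otimes_{\cS^s}\Hom(P,M),
$$
where $\vartheta_s$ is the wall-crossing functor for a simple reflection $s$.

\begin{prop}\label{catO}
Let $\mathbf F$ be a $C$-linear contravariant functor from $\OO_0$ to complexes of vector spaces with bounded cohomology, which preserves short exact sequences. Suppose that $\mathbf F$ takes the trivial representation to an acyclic complex, and that $\mathbf F(P)$ has cohomology $X$ in a single degree. Then $\D(X)=0$.
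\end{prop}

\noindent $Proof$. Let $\mathbf P$ be a projective generator. Then $\OO_0$ is the category of finite-dimensional right modules over $A=\End(\mathbf P)$, a finite-dimensional algebra of finite global dimension. Now $B=\mathbf F(\mathbf P)$ is a complex of right $A$-modules, and $\mathbf F(M)=\Hom_A(M,B)$ for projective $M$. Taking finite projective resolutions, we get $\mathbf F(M)\simeq R\Hom_A(M,B)$ for all $M$.

Replace $B$ by its minimal injective resolution. This is a bounded complex of direct sums of the injective hulls $I(w)$ of the simple modules $L(w\cdot0)$. The module $I(1)$ occurs in degree $i$ only if $\Ext^i(L(0),B)\neq0$, so by hypothesis it does not occur. If $w\neq1$, pick a simple reflection $s$ with $ws<w$. Then $I(w)$ is a summand of $\vartheta_sI(ws)$, and $\D$ kills $\Hom(P,I(w))$ by Lemma \ref{dirac}. Thus $X$ is the only cohomology of a bounded complex of $\cS/Q$-modules, all killed by $\D$. Working inwards from both ends, we find that $\D(X)=0$. $\square$

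\section{Unitary Shimura varieties}

\subsection{The setup}

Until the end of section 5, $\rho$ is as in Theorem A, with $n\geq2$. We make three further assumptions, which will be removed in section 6.

\begin{enumerate}
\item[(H1)] $F$ contains an imaginary quadratic field $F_0$ in which $p$ splits, and the multiplier is $\mu=\epsilon^{1-n}\delta_{F/F^+}^n$.
\item[(H2)] $F/F^+$ is unramified at all finite places, and the places where $\rho$ ramifies are split over $F^+$.
\item[(H3)] $d=[F^+:\Q]\geq3$. For each $v|p$, the restriction $\rho_v$ is crystalline, and lies on the same component of its crystalline lifting space as a sum of characters.
\end{enumerate}

\noindent Let $\Sigma$ be the set of the $d$ embeddings $\tau:F\to\bar\Q_p$ extending a fixed embedding of $F_0$. Via $\iota$ it is a CM type. We collect the Hodge-Tate weights of $\rho$ in a vector
$$
h=(h_{\tau,1}\leq\cdots\leq h_{\tau,n})_{\tau\in\Sigma}\in\Z^N.
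$$
The coefficient field is a finite extension $L$ of $\Q_p$, which we enlarge when convenient.

Let $G$ be the restriction of scalars of the quasi-split unitary group of rank $n$ for $F/F^+$. It has signature $(a,b)$ at each real place, with $a=\lceil n/2\rceil$ and $b=\lfloor n/2\rfloor$. The group $G(\Q_p)$ is the product of the $\GL_n(F_v)$ over the places $v$ induced by $\Sigma$, and its Lie algebra over $C$ is $\g$. We use the Shimura datum $z\mapsto\mathrm{diag}((z/\bar z)^{\pm1}1_a,1_b)$, with a sign fixed below. It is of abelian type, and the varieties $X_K$ have dimension $D=abd$. The centralizer of the Hodge cocharacter is $M=(\GL_a\times\GL_b)^d$, with Weyl group $W_M$. We put $Z_M=C[y]^{W_M}$.

Since $\rho$ is weakly regular, there is a $w\in W$ such that
$$
\theta\overset{\text{df}}{=}wh
$$
has trivial stabilizer in $W_M$. In other words, the two copies of each repeated weight lie in different blocks. We fix $w$, and identify $\cS$ with the completion of $Z_M$ at $\theta$.

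\medskip

\noindent {\it The level:} Let $S$ be a finite set of places of $F^+$, split in $F$, containing the places above $p$, the places below those where $\rho$ ramifies, and at least one more. For $v\in S$ prime to $p$, we choose a place of $F$ above it, also denoted $v$. By [Sho, Theorem 3.7] there is an irreducible representation $\sigma_v$ of $\GL_n(\OO_{F_v})$ with the following property. A generic representation contains $\sigma_v$ if and only if its parameter has the same restriction to inertia as $\WD(\rho_v)$, and monodromy at most that of $\WD(\rho_v)$ in the dominance order on each isotypic part.

We take a neat level $K^p$ which is hyperspecial outside $S$, and which at these places $v$ is a normal subgroup of $\GL_n(\OO_{F_v})$ contained in $\ker\sigma_v$. Let $e_\sigma$ be the idempotent of $\otimes\sigma_v$.

Let $\TT$ be the $\OO_L$-algebra of spherical Hecke operators at the split places outside $S$. Then $\rho$ defines a character $\chi_\rho$ of $\TT$, and a maximal ideal $\m$. For $v\in S$ prime to $p$, and $\gamma\in W_{F_v}$, let $T_\gamma$ be the element of the Bernstein center whose value at $\pi_v$ is the trace of $\gamma$ on $\rec(\pi_v\otimes|\det|^{(1-n)/2})$. Let $\TT_C$ be generated by $\TT\otimes C$ and the $T_\gamma$. We extend $\chi_\rho$ to it by $T_\gamma\mapsto\tr\rho(\gamma)$.

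\subsection{Completed cohomology}

Let $R$ be the universal polarized deformation ring of $\bar\rho$, with multiplier $\mu$ and no ramification outside $S$. For $\tau\in\Sigma$, conjugation by $\tau$ turns a deformation $\rho_A$ into a representation $\rho_A^\tau$ of the Galois group of the normal closure of $F$. We will study
$$
\HH\overset{\text{df}}{=}e_\sigma\tilde H^D(K^p,L)_\m.
$$
The following proposition collects known results.

\begin{prop}\label{coh}
\begin{enumerate}
\item Localized at $\m$, the cohomology of $X_K$ with coefficients in $\bar\F_p$ agrees with the compactly supported cohomology, and vanishes outside degree $D$. This holds for any level at $p$, and with added level at finitely many other places.
\item The completed cohomology at $\m$ vanishes outside degree $D$. As a representation of $G(\Z_p)$, the space $\HH$ is a summand of a finite sum of copies of $\mathcal C(G(\Z_p),L)$. The ring $R$ acts on $\HH$ through the closure of $\TT$, and $T_\gamma$ acts as $\tr\rho_R(\gamma)$.
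\item For a suitable sign in the Shimura datum, there are an integer $c$ and an open subgroup $\Gamma$ of $\Gamma_\Q$ with the following property. On the dual of $\HH$, each $g\in\Gamma$ is annihilated by its characteristic polynomial on
$$
r\overset{\text{df}}{=}\epsilon^c\otimes\bigotimes_{\tau\in\Sigma}\wedge^a\rho_R^\tau.
$$
\end{enumerate}
\end{prop}

\noindent $Proof$. A system of Hecke eigenvalues in the Borel-Serre boundary comes from a proper Levi subgroup [NT], which is a product of general linear groups over $F$ and a smaller unitary group. Each factor has mod $p$ Galois representations by [Sch], so the system belongs to a reducible representation; compare [ACC, Theorem 2.4.2]. Hence the boundary does not contribute at $\m$.

The main theorem of Yang and Zhu [YZ] applies to Shimura varieties of abelian type, when $p$ exceeds the Coxeter number. It says that at a generic Satake parameter, $H^i=0$ for $i<D$ and $H^i_c=0$ for $i>D$. We apply it at a large prime $\ell$ as in the definition of decomposed generic. This gives part 1.

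The complex computing completed homology at $\m$ is perfect over $\OO_L[[G(\Z_p)]]$, so by part 1 it is a projective module in a single degree. The cohomology at finite level, with algebraic coefficients, is interior, and hence comes from discrete automorphic representations. Their transfers to $\GL_n$ [Mok2] are cuspidal, because $\bar\rho$ is irreducible. They have Galois representations satisfying local-global compatibility at all places [Car]. Smooth vectors are dense in $\HH$, and part 2 follows.

The product of our Shimura datum with that of a suitable torus is of Hodge type [RSZ]. Over a fixed number field, its Shimura varieties are disjoint unions of copies of the $X_K$. They satisfy the Eichler-Shimura relation [Wu2]. At a prime which splits completely in a large enough field, the Hecke polynomial is the characteristic polynomial of Frobenius on $r$ or its dual, and changing the sign of the datum exchanges the two cases. Part 3 follows from the Cebotarev Density Theorem. $\square$

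\medskip

\noindent Let $\rho_A$ be a deformation over an affinoid algebra, or over a completed local ring of one. We write $\Theta_\tau\in M_n(A\hat\otimes_LC)$ for its Sen operator at $\tau$, with the sign chosen so that the eigenvalues are the Hodge-Tate weights.

These operators define an action of $Z_M$ on $r\hat\otimes C$. The power sum $\sum_{i\leq a}y_{\tau,i}^j$ acts on the factor $\wedge^a\rho_A^\tau$ by the Lie algebra action of $\Theta_\tau^j$, and $\sum_{i\leq n}y_{\tau,i}^j$ acts by $\tr\,\Theta_\tau^j$. Suppose the $\Theta_\tau$ are diagonal, with entries $k_{\tau,i}$. Then $r$ is a sum of lines $r_J$, where $J=(J_\tau)$ is a family of $a$-element subsets of $\{1,\ldots,n\}$, and
\begin{equation}\label{lines}
\text{$Z_M$ acts on $r_J$ by evaluation at $y_\tau=\big((k_{\tau,i})_{i\in J_\tau},(k_{\tau,i})_{i\notin J_\tau}\big)$.}
\end{equation}
This also shows that the action is well-defined, since the generic matrix is diagonalizable. Note that it depends only on the restrictions of $\rho_A$ to the places above $p$.

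\subsection{Coherent cohomology}

We say that $\rho$ is {\it classical} if the character $\chi_\rho$ of $\TT_C$ occurs in $e_\sigma H^i(X^{\mathrm{tor}}_{K^pK_p},\mathcal V)$ for some $i$ and $K_p$. Here $\mathcal V$ is the canonical extension of the automorphic bundle attached to some irreducible algebraic representation $V$ of $M$.

\begin{prop}\label{class}
If $\rho$ is classical, there is a cuspidal representation $\Pi$ of $\GL_n(\A_F)$, with the expected infinitesimal character, which satisfies (\ref{lgc}) at almost all places, and at all places $v\nmid p$ split over $F^+$.
\end{prop}

\noindent $Proof$. By [Su], coherent cohomology is the $(\mathfrak p,K_\infty)$-cohomology of the space of all automorphic forms, tensored with $V$. Here $\mathfrak p$ is the Hodge parabolic. Only one infinitesimal character contributes. It is integral and $M$-regular, so its entries have multiplicity at most two. By Franke's filtration [Fr, Theorem 14], $\chi_\rho$ occurs in the cohomology of $e_\sigma\mathrm{Ind}_{\mathbf Q}^G(\pi')$, where $\pi'$ is a twist of a discrete representation of the Levi subgroup $\prod\GL_{k_i}\times\mathrm U(n-2k)$ of a parabolic $\mathbf Q$.

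The components of $\pi'$ on the $\GL_{k_i}$ are cohomological. Indeed, at a real place $\mathfrak p$ is the stabilizer of a maximal definite subspace, and $\mathfrak q$ is the stabilizer of an isotropic flag. These are transversal. So $\mathfrak p+\mathfrak q$ is the whole Lie algebra, and the image of $\mathfrak p\cap\mathfrak q$ in the Levi quotient contains the complexified Lie algebra of each $\GL_{k_i}(\C)$. The claim then follows from Shapiro's lemma and the Hochschild-Serre spectral sequence. Hence the cuspidal constituents of these components have Galois representations [HLTT].

The unitary component has a parameter $\boxplus\,\Pi_j\boxtimes[d_j]$, with each $\Pi_j$ conjugate self-dual of sign $(-1)^{n-d_j}$ [Mok2]. After a twist, $\Pi_j$ is weakly regular, algebraic and odd in the sense of [FP, section 9]. Such a representation has a Galois representation, compatible with it at the unramified places, and with the Sen weights given by its infinitesimal character [BP, Theorem 6.11.2].

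By Cebotarev, $\rho$ is a sum of twists of all these representations, and of the conjugate duals of those coming from the $\GL_{k_i}$. But $\rho$ is irreducible. Therefore $\mathbf Q=G$, and the parameter of $\pi'$ is a single cuspidal $\Pi$, with Galois representation $\rho$.

At split places $\Pi_v\simeq\pi'_v$, so it remains to consider $v\in S$ prime to $p$. The eigenvalues of the $T_\gamma$ show that the two sides of (\ref{lgc}) have the same semisimplification. As $\Pi_v$ is generic, its monodromy operator $N_\Pi$ lies in the open orbit. So on each isotypic part for $W_{F_v}$, the rank of $N_\rho^j$ is at most that of $N_\Pi^j$. As $\Pi_v$ contains $\sigma_v$, the total ranks satisfy the opposite inequality. Thus all these ranks agree, and they determine the isomorphism class. $\square$

\section{Eigenvarieties}

\subsection{The patched eigenvariety}

The patching construction of [CEGGPS, section 2] and [BHS1, section 3] is written for definite unitary groups. It uses two properties of the localized cohomology. One is that it lives in a single degree, and so is free over the relevant group rings. The other is that it comes from automorphic representations satisfying local-global compatibility. Both hold here, by Proposition \ref{coh}.

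We thus obtain a Banach representation $\HH_\infty$ of $G(\Q_p)$, with an action of a ring $R_\infty$. This is a power series ring over the completed tensor product of the reduced, $p$-torsion free lifting rings at the places in $S$. It has a surjection to $R$, and it is an algebra over a power series ring $S_\infty$ with augmentation ideal $\mathfrak a$. The dual of $\HH_\infty$ is finite projective over $S_\infty[[G(\Z_p)]][1/p]$, and $\HH_\infty[\mathfrak a]=\HH$. The generic fiber of $R_\infty$ is
$$
\X_\infty=\X^p\times\X_p\times\mathbb U,
$$
where the first two factors parametrize local lifts away from $p$ and at $p$, and $\mathbb U$ is an open polydisc. The representation $\rho$ defines a point $z_0$ of $\X_\infty$.

Let $T\subset B$ be the diagonal torus and the upper triangular Borel subgroup of $G(\Q_p)$. For $g\in\Z^N$, let $[g]$ be the character $t\mapsto\prod\tau(t_i)^{-g_{\tau,i}}$ of $T$. By class field theory, $[g]\unr(\varphi)$ is the family of crystalline characters with Hodge-Tate weights $g$ and Frobenius eigenvalues $\varphi=(\varphi_{v,i})$, whenever it is unitary. For any character $\delta$ of $T$, we denote its Sen weights by $k_{\tau,i}$. We call $\varphi$ {\it generic} if $\varphi_{v,i}/\varphi_{v,j}\notin\{1,q_v\}$ for $i\neq j$.

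Let $X_\tri\subset\X_p\times\hat T$ be the trianguline variety, that is, the Zariski closure of the set of trianguline lifts with regular parameter. Emerton's Jacquet module [Em] of the analytic vectors in $\HH_\infty$ is dual to a coherent sheaf $\mathcal M_\infty$ on $\X_\infty\times\hat T$, with support $\E_\infty$. As in [BHS1], we twist the characters by $\delta_B\cdot(1,\epsilon,\ldots,\epsilon^{n-1})$, so that they become trianguline parameters. A trivial parameter then corresponds to the weight $-\varrho$. In the same way $\HH$ gives $\mathcal M$ and $\E$, with $S_\infty$ replaced by $\OO_L$. We use the following results.

\begin{enumerate}
\item[(E1)] The completed stalks of $\mathcal M_\infty$ are finite free over the completed local rings of $(\mathrm{Spf}\,S_\infty)^{\mathrm{rig}}$ times weight space, and similarly for $\mathcal M$. See [BHS1, Proposition 3.11].
\item[(E2)] $\E_\infty$ and $\E$ are reduced, and $\E_\infty$ is a union of irreducible components of $\X^p\times X_\tri\times\mathbb U$. On both, $\Theta_\tau$ has characteristic polynomial $\prod_i(X-k_{\tau,i})$. See [BHS1, Corollaire 3.20 and Th\'eor\`eme 3.21] and [Ch, Proposition 3.9].
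\item[(E3)] Let $\mathfrak c$ be a component of $\X^p$, and $\mathfrak c'$ a component of the crystalline locus in $\X_p$ with strictly increasing weights $h'$. Suppose that $\mathfrak c\times\mathfrak c'\times\mathbb U$ contains the point of an automorphic representation contributing to $\HH$. Then $\E_\infty$ contains $(z,[h']\unr(\varphi))$ for every $z$ in this product, and every generic ordering $\varphi$ of its Frobenius eigenvalues. See [CEGGPS, section 4] and the proof of [BHS1, Proposition 3.27].
\item[(E4)] If $g\in Wh$ and $(z,[g]\unr(\varphi))\in\E_\infty$, then $(z,[h]\unr(\varphi))\in\E_\infty$. This is a case of [BHS2, Theorem 5.5], since the first weight is strongly linked to the second.
\item[(E5)] $X_\tri$ is locally irreducible at any point with parameter $[h]\unr(\varphi)$, if $\varphi$ is generic. For weights with repetitions, this is a theorem of Wu [Wu1].
\end{enumerate}

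\noindent Consider pairs $(z,\varphi)$, where $z$ is crystalline of weight $h$ at $p$, and $\varphi$ is an ordering of its Frobenius eigenvalues. We call such a pair {\it good} if:

\begin{itemize}
\item $\varphi$ is generic, and each $\varphi_{v,1}\cdots\varphi_{v,i}$ is a simple eigenvalue on $\wedge^iD_{\mathrm{cris}}$.
\item For each $\tau$ and $i$, the span of the first $i$ eigenvectors has weights $h_{\tau,1},\ldots,h_{\tau,i}$.
\end{itemize}

\noindent A good pair is trianguline with regular parameter $[h]\unr(\varphi)$. Crystalline lifting spaces are smooth, and their completed local rings are formally smooth over the deformations of the filtered $\varphi$-module [Kis]. Hence the good pairs are Zariski open and dense among all pairs. In particular, every pair defines a point of $X_\tri$.

\begin{prop}\label{approx}
There is an ordering $\varphi_0$ of the Frobenius eigenvalues of $\rho$, such that every neighborhood of $(z_0,\varphi_0)$ contains a good pair $(z,\varphi)$ with $(z,[h]\unr(\varphi))\in\E_\infty$.
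\end{prop}

\noindent $Proof$. For $v\in S$ prime to $p$, the lifts having the same inertial type and monodromy as $\rho_v$ have a union of components as their closure [Sho, Proposition 3.6]. Choose one of these components through $\rho_v$, and let $\mathfrak c\subset\X^p$ be their product.

We first check the hypothesis of (E3), for this $\mathfrak c$ and any $\mathfrak c'$ which contains a sum of characters. By [BLGGT, Theorem 4.3.1], $\bar\rho$ has a polarized lift, unramified outside $S$, on $\mathfrak c\times\mathfrak c'$. This lift is regular, so it is automorphic over $F_1$ by [BLGGT, Theorem 4.2.1], and then over $F$ by solvable descent. By [Mok2] it comes from a cuspidal representation of $G$, which is in the discrete series at infinity and spherical outside $S$. It contains the types $\sigma_v$ by the choice of $\mathfrak c$, so it contributes to $\HH$.

Let $\mathfrak c_p$ be the crystalline component of weight $h$ through $\rho$. The space of pairs over $\mathfrak c_p$ is finite flat over it. Let $Z$ be any of its irreducible components. Then $Z$ surjects onto $\mathfrak c_p$, and we take $\varphi_0$ from a point of $Z$ above $\rho$.

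By (H3), $Z$ also has a point $(z_1,\varphi_1)$ where $z_1$ is a sum of characters. After twisting these by unramified characters with trivial reduction, which does not leave $\mathfrak c_p$, we may assume $\varphi_1$ is generic. Listed in the order given by $\varphi_1$, the characters form a tuple
$$
\psi=[g]\unr(\varphi_1),\qquad g\in Wh.
$$
For $m\in\Z^N$, let $\eta_m$ be the character of $T$ which equals $[m]$ on units, and is trivial on fixed uniformizers. Take $m_{\tau,i}=i\cdot j!$ and let $j\to\infty$, so that $\eta_m\to1$. For large $j$, the sum $z_m$ of the characters in $\psi\eta_m$ is a crystalline lift, with strictly increasing weights $g+m$ and generic eigenvalues. By (E3), $\E_\infty$ contains $\mathfrak c\times\{(z_m,\psi\eta_m)\}\times\mathbb U$. As it is closed, it contains $\mathfrak c\times\{(z_1,\psi)\}\times\mathbb U$. By (E4), it then contains
$$
\mathfrak c\times\{(z_1,[h]\unr(\varphi_1))\}\times\mathbb U.
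$$
By (E5), only one component $Y$ of $X_\tri$ passes through the middle point. Applying (E2) at a point of $\mathfrak c$ which lies on no other component, we find that $\E_\infty\supset\mathfrak c\times Y\times\mathbb U$. Finally, the image of $Z$ in $X_\tri$ is irreducible and passes through that same point, so it lies in $Y$. The good pairs are dense in $Z$, and we are done. $\square$

\subsection{Non-vanishing of Dirac homology}

Let $E$ be the irreducible algebraic representation of $G$ with extremal weight $h$. The Jacquet modules of $\HH_\infty\otimes E$ and $\HH\otimes E$ give coherent sheaves $\mathcal N_\infty$ and $\mathcal N=\mathcal N_\infty/\mathfrak a$. (They are instances of the sheaves attached to objects of category $\OO$ in [HHS].) Tensoring with $E$ preserves projectivity, so (E1) holds for them too.

A $B$-stable flag in $E$ induces filtrations of these sheaves, whose graded pieces are the translates of $\mathcal M_\infty$ and $\mathcal M$ by the weights of $E$. Indeed, by projectivity the flag remains exact on the Banach modules from which the sheaves are built, and slope decompositions are exact.

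Suppose $z$ has Sen weights $h$. Let $\hat N$ be the completed stalk of $\mathcal N_\infty$, or of $\mathcal N$, at $(z,\unr(\varphi))$. It is flat over the completed local ring $\Lambda=L[[\xi]]$ of weight space, where $\xi=(\xi_{\tau,i})$ are the Sen weights of the character. By (E2), only the extremal weights of $E$ contribute. Thus the graded pieces of $\hat N$ are the stalks $\hat M_g$ of $\mathcal M_\infty$, or of $\mathcal M$, at $(z,[g]\unr(\varphi))$, one for each $g\in Wh$. On $\hat M_g$, the eigenvalues of the $\Theta_\tau$ are
\begin{equation}\label{k}
k=g+\xi.
\end{equation}
Different $g$ give different characteristic polynomials, so the filtration splits over the fraction field of $\Lambda$.

We let $X_\infty(z,\varphi)$, respectively $X(z,\varphi)$, be the localization at $\theta$ of the $Z_M$-module $(r\otimes\hat N/\xi)\hat\otimes C$. Here the first tensor product is over the deformation ring, and $Z_M$ acts on $r$.

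\begin{lem}\label{cube}
$Z_M$ acts on these modules through an Artinian quotient of $\cS/Q$. If $(z,\varphi)$ is a good pair with $(z,[h]\unr(\varphi))\in\E_\infty$, then $\D(X_\infty(z,\varphi))\neq0$.
\end{lem}

\noindent $Proof$. By (\ref{k}), the maximal ideal of $h$ in $C[y]^W$ acts nilpotently modulo $\xi$, and $Z_M$ is finite over this ring. Now look at the $\theta$-part of $(r\otimes\hat N)\hat\otimes C$, before reducing modulo $\xi$. Over the fraction field of $C[[\xi]]$, (\ref{lines}) shows that it is a sum of eigenspaces, on each of which $y-\theta$ is a permutation of $\xi$. So $Q$ acts as $Q(\xi)$. By flatness this holds integrally, which proves the first claim.

Let $(z,\varphi)$ be good. We claim that $\hat M_g=0$ for $g\neq h$. At any point of $X_\tri$ with parameter $\delta$, the $i$th exterior power of the $(\varphi,\Gamma)$-module receives a nonzero map from the rank one module of $\delta_1\cdots\delta_i$. This follows by semicontinuity from the finiteness theorem of [KPX]. For $\delta=[g]\unr(\varphi)$, it says that the eigenline for $\varphi_{v,1}\cdots\varphi_{v,i}$ has $\tau$-weight at most $g_{\tau,1}+\cdots+g_{\tau,i}$ when read on the source, and that the map can only raise this weight. In other words
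$$
g_{\tau,1}+\cdots+g_{\tau,i}\leq h_{\tau,1}+\cdots+h_{\tau,i}
$$
for all $\tau$ and $i$. As $g$ is a permutation of the increasing sequence $h$, this forces $g=h$.

Thus $\hat N=\hat M_h\neq0$. At a regular trianguline point, the triangulation extends over the completed local ring of $X_\tri$; see [BHS1, Th\'eor\`eme 2.6] and its proof. So $\Theta_\tau$ is upper triangular, with diagonal $h_\tau+\xi_\tau$. By Hensel's lemma it is a sum of blocks of size one, and of one block
$$
\begin{pmatrix}h_{\tau,i}+\xi_{\tau,i}&s_j\\0&h_{\tau,i}+\xi_{\tau,i+1}\end{pmatrix}
$$
for each repetition $h_{\tau,i}=h_{\tau,i+1}$. We index the repetitions by $j=1,\ldots,e$. Each $s_j$ lies in the maximal ideal, because $z$ is Hodge-Tate.

The $\theta$-part of $r$ is the tensor product of these $e$ blocks and a line. Let $y_j'$ and $y_j''$ be the two coordinates at which $\theta$ takes the $j$th repeated value, with $y_j'$ in the first block of $M$. By (\ref{lines}), $y_j'$ acts as the matrix above, $y_j'+y_j''$ acts as its trace, and each remaining coordinate acts as one of the $h_{\tau,i}+\xi_{\tau,i}$. Modulo $\xi$, we are in the situation of part 2 of Lemma \ref{dirac}, with $x_j=(y_j'-y_j'')/\sqrt2$ and $X_0=(\hat M_h/\xi)\hat\otimes C$. $\square$

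\begin{prop}\label{nonzero}
$\D(X(z_0,\varphi_0))\neq0$.
\end{prop}

\noindent $Proof$. Restrict $r\otimes\mathcal N_\infty$ to the locus of unramified characters, and extend scalars to $C$. The first assertion of Lemma \ref{cube} spreads from the stalk at $(z_0,\varphi_0)$ to an affinoid neighborhood. There, the Dirac homology of the $\theta$-part is a coherent sheaf, with completed stalks $\D(X_\infty(z,\varphi))$. Its support is closed. By Proposition \ref{approx} and Lemma \ref{cube}, the support contains $(z_0,\varphi_0)$.

By (E1), the ideal $\mathfrak a$ is generated by a sequence which is regular on $X_\infty(z_0,\varphi_0)$, and the quotient is $X(z_0,\varphi_0)$. If $t$ is a nonzerodivisor on $X$, then $\D(X)/t$ embeds in $\D(X/t)$. We conclude by applying Nakayama's lemma once for each generator. $\square$

\section{Classicality}

\subsection{Geometric Sen theory}

We recall the results of [RC], which hold for any Shimura variety. Let $\OO^\la$ be the sheaf of locally analytic functions on the toroidal compactification of infinite level at $p$, over $C$. The Hodge-Tate period map goes to the flag variety of a parabolic subgroup with Levi quotient $M$. An algebraic representation $V$ of this parabolic gives an equivariant bundle, and we let $\OO(V)$ be its tensor product with $\OO^\la$. If $V$ is a representation of $G$, then $\OO(V)=\OO^\la\otimes V$.

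\begin{enumerate}
\item[(S1)] The $i$th cohomology group of $\OO^\la$ is $(\tilde H^i(K^p)\hat\otimes C)^\la$.
\item[(S2)] The bundle of nilradicals acts trivially on $\OO^\la$. So for a representation $V$ of $M$, the Lie algebra of $M$ acts on $\OO(V)$, locally on the flag variety. The center $Z_M$ of its enveloping algebra acts globally. This action commutes with $G(\A_f)$, and it extends the action of $Z(\g)=C[y]^W$.
\item[(S3)] The groups in (S1) have an arithmetic Sen operator. It is given by the Hodge cocharacter, that is, by an element $c'\pm\sum_\tau\sum_{i\leq a}y_{\tau,i}$ of $Z_M$, with $c'$ a constant.
\item[(S4)] For a representation $V$ of $M$, the sheaf $H^j(\g,\OO(V))$ is the direct limit over $K_p$ of the coherent sheaves $\mathcal V\otimes\Omega^j(\log)$, up to a Tate twist.
\end{enumerate}

\noindent The first three are stated in [RC, section 1.1]. The last follows from the vanishing of higher locally analytic vectors, which underlies (S1), together with the Hodge-Tate computation of pro-Kummer-\'etale cohomology; see also [BCGP2, section 4]. We refer to the action in (S2) as the {\it geometric} action of $Z_M$.

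\subsection{The Galois action}

Let $\hat N$ now be the completed stalk of $\mathcal N$ at $(z_0,\unr(\varphi_0))$. It is finite free over $\Lambda$, and it is nonzero by Proposition \ref{nonzero}. Its quotients by the powers of $(\xi)$ are dual to finite-dimensional generalized eigenspaces in $\HH^\la\otimes E$. So $\Gamma$ acts on $\hat N$, and $Z_M$ acts geometrically on $\hat N\hat\otimes C$.

Let $A$ be the $\Lambda$-algebra generated by $R$ in $\End(\hat N)$. It is local, and finite and torsion free over $\Lambda$. It is also reduced, by (E2) and the splitting of the filtration noted after (\ref{k}). We view $r$ as a representation over $A$.

The reduction of $r$ at the closed point may well be reducible, for instance when $\rho$ is symplectic or a base change. However, this can only happen in codimension two:

\begin{lem}\label{big}
Let $\mathfrak q$ be a prime of $A$ such that $\mathfrak q\cap\Lambda$ has height at most one. Then the Zariski closure of $\Gamma$ in $\prod_\tau\GL_n$, over the residue field of $\mathfrak q$, contains $\prod_\tau\mathrm{SL}_n$.
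\end{lem}

\noindent $Proof$. Let $\mathbf G$ be the identity component of the closure. Sen operators are functorial for finite $A$-modules with Galois action, and are compatible with tensor products. So $(\Theta_\tau)$ preserves every line which is stable under an open subgroup of $\Gamma$, in every tensor construction. By Chevalley's theorem it lies in the Lie algebra of $\mathbf G$, after an extension of scalars.

Its $nd$ eigenvalues are the entries of $g+\xi$ for some $g\in Wh$. Two independent $\Z$-linear relations among them would generate an ideal of height two inside $\mathfrak q\cap\Lambda$. Hence $\mathbf G$ has rank at least $nd-1$.

All $d$ projections of $\mathbf G$ are conjugate to the connected monodromy group of $\rho_A$ modulo $\mathfrak q$. As $d\geq2$, this group has rank $n$. It is irreducible, because $\rho$ is strongly irreducible. So it is $\GL_n$.

By Goursat's lemma, $\Sigma$ is partitioned into classes, such that the derived Lie algebra of $\mathbf G$ has one factor $\mathfrak{sl}_n$ for each class. The group $\Gamma_{F_0}$ acts transitively on $\Sigma$ and preserves the partition, so the classes have a common size $m$. If $m\geq2$, the rank is at most
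$$
d+\tfrac12(n-1)d<nd-1,
$$
since $d\geq3$ and $n\geq2$. Therefore $m=1$. $\square$

\begin{prop}\label{morita}
After shrinking $\Gamma$, there is an $A$-module $N'$ and an isomorphism $\hat N\simeq r\otimes_AN'$ of $A[\Gamma]$-modules. Under this isomorphism, the geometric action of $Z_M$ is the action on $r$ defined in section 3.2.
\end{prop}

\noindent $Proof$. We begin at a geometric generic point $\eta$ of $A$, with an argument of the kind used by Nekov\'a\v r [Nek]. Shrink $\Gamma$ so that its Zariski closure $\mathbf G$ in $\GL(r_\eta)\times\GL(\hat N_\eta)$ is connected. The relation in part 3 of Proposition \ref{coh} holds on all of $\mathbf G$. Choose a Levi subgroup of $\mathbf G$, with maximal torus $\mathbf S$.

By Lemma \ref{big}, $r_\eta$ is irreducible, and its weights are distinct and form one Weyl orbit. The relation shows that each weight of $\mathbf S$ on $\hat N_\eta$ is a weight of $r_\eta$. So for the Levi subgroup, $\hat N_\eta$ is a multiple of $r_\eta$.

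The Lie algebra of the unipotent radical lies in $\End(\hat N_\eta)$, so its weights lie in the root lattice. If it is nonzero, it therefore has a zero weight, and $\mathbf S$ commutes with some $u\neq1$ in the radical. Take $s\in\mathbf S$ with distinct eigenvalues on $r_\eta$. By the relation, $su$ is killed by a separable polynomial, which is absurd. Thus $\hat N_\eta$ is a multiple of $r_\eta$ for $\Gamma$.

It follows that $\End_A(r)$ acts on $\hat N\otimes\mathrm{Frac}(\Lambda)$, extending the action of $A[\Gamma]$. Let $\mathfrak r$ be a height one prime of $\Lambda$. By Lemma \ref{big}, Burnside's theorem and Nakayama's lemma, the map $A[\Gamma]\to\End_A(r)$ is surjective after localizing at $\mathfrak r$. So $\End_A(r)$ preserves $\hat N_{\mathfrak r}$. But $\hat N$ is free over $\Lambda$, so
$$
\hat N=\bigcap_{\mathfrak r}\hat N_{\mathfrak r}.
$$
Hence $\hat N$ is a module over the matrix algebra $\End_A(r)$, which gives the isomorphism.

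The two actions of $Z_M$ may be compared at the generic points, where the $\Theta_\tau$ have eigenvalues $k=g+\xi$. There $Z(\g)$ acts through $y=k$, since $\hat M_g$ is dual to a space of highest weight vectors of weight $-k-\varrho$. So the geometric action is diagonalizable, and its eigenvalues are among the characters in (\ref{lines}).

The Sen operator acts on $r_J\otimes N'$ as $\sum_Jk_{\tau,i}$ plus a constant. By (S3), it acts on the geometric eigenspace with index $J'$ as $\pm\sum_{J'}k_{\tau,i}$ plus a constant. The $\xi_{\tau,i}$ are independent variables, so these can be equal only when $J=J'$. Thus the two decompositions coincide. (The observation that the Sen operator determines the rest in general weight is also used in [JP].) $\square$

\medskip

\noindent Let $X^{\mathrm{geo}}$ be the $\theta$-part of $(\hat N/\xi)\otimes C$ for the geometric action. As an $A$-module, $\hat N$ is a sum of copies of $N'$. So Proposition \ref{morita} shows that the $Z_M$-module $X(z_0,\varphi_0)$ is a sum of copies of $X^{\mathrm{geo}}$. By Proposition \ref{nonzero},
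\begin{equation}\label{geo}
\D(X^{\mathrm{geo}})\neq0.
\end{equation}

\subsection{Translation to regular weight}

\begin{thm}\label{main}
Under the hypotheses of section 3.1, $\rho$ is classical.
\end{thm}

\noindent $Proof$. We assume it is not, and construct a functor as in Proposition \ref{catO} which contradicts (\ref{geo}). The proof is divided into four steps.

\medskip

\noindent {\bf Step 1}: {\it A complex on which all operators commute.}

\medskip

\noindent Let $\mathcal X$ be the inverse limit of the topological spaces of the adic toroidal compactifications, over all levels and cone decompositions. It is a spectral space of dimension at most $D$, with an action of $G(\A_f)$. We regard $\OO(V)$ as a sheaf on $\mathcal X$, by taking the direct limit.

A spectral space is the limit of its finite $T_0$ quotients. The cohomology of a sheaf is computed by the direct limit of the standard cochain complexes of these finite ordered sets. We apply this to $\OO(V)$, take $K^p$-invariants, and apply $e_\sigma$. Call the result $\mathcal K(V)$.

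Each cochain is a finite collection of sections over quasi-compact opens, so it is locally analytic for $G(\Q_p)$. The group $G(\Q_p)$, its Lie algebra, and the distributions on $G(\Z_p)$ therefore act on the complex itself. They commute with $\TT_C$, and with $Z_M$ when $V$ is a representation of $M$.

For $Y$ in category $\OO$, with integral weights, we put
$$
\mathcal K(Y,V)\overset{\text{df}}{=}C^\bullet(\g,\Hom_C(Y,\mathcal K(V))).
$$
This computes $R\Hom_\g(Y,\mathcal K(V))$. It is exact in $Y$, and has bounded cohomology. The action of $\mathfrak b$ on $Y$ integrates to an algebraic action. So $B$, and the distributions on $B_0=B\cap G(\Z_p)$, act on $\mathcal K(Y,V)$, functorially in $Y$ and $V$.

Choose a distribution $\tilde e$ on $B_0$ which restricts to the Haar probability measure on locally constant functions. Let $U=\sum nt$ be the usual Hecke operator of a strictly contracting $t\in T$, with fixed coset representatives $n$. The dual of $\hat N/\xi$ is a space of $B_0$-invariant vectors in $\Hom_\g(M(-\varrho),\HH^\la\otimes E)$. Let $u\neq0$ be the eigenvalue of $U$ on it, and put
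$$
t_0=1-u^{-1}U\tilde e.
$$
Finally, only finitely many maximal ideals of $\TT$ occur in completed cohomology. Choose $t_1\in\TT$ which is killed by $\chi_\rho$, and lies in none of them except $\m$.

\medskip

\noindent {\bf Step 2}: {\it The functor.}

\medskip

\noindent Recall that $\theta=wh$, and put $\theta'=wy_0$. Both $h$ and $y_0$ are increasing, so $\theta$ lies in the closure of the Weyl chamber of $\theta'$. In particular, they are regular for $M$, and lie in the same chamber for $M$. Let $V$ be the irreducible representation of $M$ which defines the translation functor from $\theta$ to $\theta'$.

The ring $Z_M$ acts on $\OO(V)$ in two commuting ways. The {\it first} action is through the factor $\OO^\la$, and the {\it second} is the one in (S2). By Kostant's theorem [BG, Theorem 2.5], $Z_M\otimes Z_M$ acts through the ring of functions on the union of the graphs of the translations by the weights of $V$. Near $(\theta,\theta')$ this union is a single graph. So on a generalized eigenspace for $(\theta,\theta')$, the two actions define the same action of $\cS$.

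For a finite set $I$ of commuting operators on a complex, let $R\Gamma_I$ denote the tensor product with all the complexes $C[t]\to C[t^{\pm1}]$, for $t\in I$. It is acyclic if some $t$ is invertible on cohomology. If $I$ acts locally finitely on cohomology, it extracts the generalized kernel.

Let $I$ consist of $t_0$ and $t_1$, of generators of the ideal of $\theta$ for the first action, and of generators of the ideal of $\theta'$ for the second. We define
$$
\mathbf F(Y)\overset{\text{df}}{=}\big(R\Gamma_I\mathcal K(Y,V)\big)_{\chi_\rho},
$$
where the subscript denotes localization at the kernel of $\chi_\rho$ in $\TT_C$.

If $Y$ is trivial, (S4) shows that the cohomology of $\mathcal K(Y,V)$ has a finite filtration by subquotients of direct limits of coherent cohomology groups. Note that $\Omega^j(\log)$ is itself an automorphic bundle. Since $\rho$ is not classical, $\mathbf F(Y)$ is then acyclic.

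\medskip

\noindent {\bf Step 3}: {\it Let $P_h$ be the summand of $M(-\varrho)\otimes E^\vee$ with central character $h$. Then}
$$
R\Gamma_{\theta,\theta'}\mathcal K(P,V)\simeq R\Gamma_\theta\mathcal K(P_h,1),
$$
{\it compatibly with $t_0$, $\TT_C$, and the first action of $Z_M$.}

\medskip

\noindent Let $E'$ be the irreducible representation of $G$ which defines the translation functor from $y_0$ to $h$. The summand of $P_h\otimes E'^\vee$ in $\OO_0$ is obtained by translating the projective module $M(-\varrho)$ out of all the walls. So it is $P$; see [Hum, chapter 7]. The other summands have other central characters, and are killed by $R\Gamma_{\theta'}$. Thus the left-hand side is
$$
R\Gamma_{\theta,\theta'}\mathcal K(P_h\otimes E'^\vee,V)=R\Gamma_{\theta,\theta'}\mathcal K(P_h,V\otimes E').
$$
As a representation of the parabolic, $E'$ has a filtration whose graded pieces are irreducible representations $E_j$ of $M$. On $\OO(V\otimes E_j)$, (S2) gives a third action of $Z_M$. Consider its eigenvalues on the cohomology of $R\Gamma_{\theta,\theta'}\mathcal K(P_h,V\otimes E_j)$. They lie in $W\theta$, because $P_h$ has central character $h$. They are also translates of $\theta'$ by weights of $E_j$, by Kostant's theorem.

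As $\theta$ lies in the closure of the chamber of $\theta'$, the only weight of $E'$ which moves $\theta'$ into $W\theta$ is the extremal weight moving it to $\theta$ [Hum, Lemma 7.5]. So a single $E_j$ contributes, namely $V^\vee$, and the third eigenvalue is $\theta$. It remains to see that evaluation induces a quasi-isomorphism
$$
R\Gamma_{\theta,\theta',\theta}\mathcal K(P_h,V\otimes V^\vee)\longrightarrow R\Gamma_\theta\mathcal K(P_h,1).
$$
Both $R\Hom_\g(P_h,-)$ and cohomology on $\mathcal X$ commute with direct limits, so this can be checked on stalks. There it is the counit of the adjunction between the translation functors for $M$, from $\theta$ to $\theta'$ and back. These are inverse equivalences on all modules with the given generalized central characters [BG, Theorem 4.1], since $\theta$ and $\theta'$ lie in the same open chamber for $M$.

\medskip

\noindent {\bf Step 4}: {\it $\mathbf F(P)$ has cohomology only in degree $D$, and the dual of $X^{\mathrm{geo}}$ is a summand of it.}

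\medskip

\noindent By (S1) and Proposition \ref{coh}, $t_1$ is invertible on all of the cohomology of $\mathcal K(1)$, except for the summand $\HH_C^\la=(\HH\hat\otimes C)^\la$ in degree $D$. This is a summand of a finite sum of spaces of locally analytic functions on $G(\Z_p)$. By the Poincar\'e lemma,
$$
\Ext^i_\g(M(-\varrho),\HH_C^\la\otimes E)=H^i(\mathfrak b,\HH_C^\la\otimes E\otimes\varrho)=0,\qquad i>0.
$$
For $i=0$ we get a smooth representation of $B_0$. The operator $t_0$ is the identity on the kernel of $\tilde e$, and it is $1-u^{-1}U$ on the invariants. The invariants are a union of Banach spaces on which $U$ is compact [Em, section 4.2]. By Riesz theory, the generalized kernel of $t_0$ is finite-dimensional, and $t_0$ is invertible on a complement.

Together with Step 3, this shows that $\mathbf F(P)$ has a single cohomology group $X$, in degree $D$. It is the generalized eigenspace for $(u,\chi_\rho,\theta)$ in
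$$
\Hom_\g(M(-\varrho),\HH_C^\la\otimes E)^{B_0}.
$$
Decomposing it under $T$, we find the dual of $X^{\mathrm{geo}}$ as one of the summands. Here $\cS$ acts through the first action of $Z_M$.

We must compare this with the action of $\cS$ through $\End(P)$. The natural map from $X$ to $\Ext^D_\g(P,\mathcal K(V))$ is injective. Indeed, after Step 3 and the edge map, it becomes the inclusion of $X$ in $\Hom_\g(P_h,\HH_C^\la)$. On an Ext group, the actions of $Z(\g)$ through the two arguments agree. On $\mathcal K(V)$, it acts through the second action of $Z_M$. By Step 2, the two structures of $\cS$-module on $X$ therefore differ only by the permutation $w$ of the variables.

Hence $\D(X)\neq0$ by (\ref{geo}), whereas $\D(X)=0$ by Proposition \ref{catO}. $\square$

\section{Descent and consequences}

\subsection{Descent to the base field}

The patching lemma of [Sor] descends Galois representations from a family of cyclic extensions. We need its automorphic counterpart. Arguments of this type go back to Blasius and Ramakrishnan; see [Ram, section 3.6].

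\begin{lem}\label{descent}
Let $\rho$ be strongly irreducible. Let $\mathcal I$ be a set of cyclic extensions of $F$, of a fixed prime degree, such that each finite place $v\nmid p$ splits in infinitely many of them. If $\rho|_{\Gamma_E}$ is automorphic for all $E\in\mathcal I$, then $\rho$ is automorphic.
\end{lem}

\noindent $Proof$. Let $\Pi(E)$ correspond to $\rho|_{\Gamma_E}$. On no open subgroup is $\rho$ isomorphic to a non-trivial twist of itself by a character of finite order. So all base changes below are cuspidal, and have no such self-twists [AC].

Fix $E_0\in\mathcal I$. By strong multiplicity one, $\Pi(E_0)$ is Galois invariant, so it is the base change of a cuspidal $\Pi$. For $E\neq E_0$, the representations $\Pi_E$ and $\Pi(E)$ have the same base change to $EE_0$. Thus $\Pi(E)=(\Pi\otimes\eta_E)_E$ for a unique character $\eta_E$ of $\Gal(E_0/F)$.

If $E_0\not\subset EE'$, base change to $EE'$ shows that $\eta_E=\eta_{E'}$. Any two members can be compared with a third in this way, so $\eta_E$ is independent of $E$. Twisting $\Pi$ by it, we get $\Pi_E=\Pi(E)$ for all $E\neq E_0$. Each $v\nmid p$ splits in such an $E$, so (\ref{lgc}) holds at $v$. $\square$

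\medskip

\noindent {\it Proof of Theorem A.} The case $n=1$ is class field theory, so let $n\geq2$. Fix a prime $\ell$ as in the definition of decomposed generic. We only use extensions in which the places above $\ell$ split, and which are linearly disjoint from the compositum of $F_1(\zeta_p)$ and the field cut out by $\bar\rho$. These preserve the hypotheses. The second condition excludes finitely many extensions of prime degree. We prescribe local behavior by the Grunwald-Wang theorem.

Suppose first that (H1)--(H3) hold. Theorem \ref{main} and Proposition \ref{class} give $\Pi$, and it remains to check (\ref{lgc}) at a place $v$ which is inert over $F^+$. Choose a totally real quadratic extension $E^+/F^+$ whose completion below $v$ is $F_v$. Then $E=FE^+$ satisfies (H1)--(H3), the place $v$ splits in $E$, and the places above it are split over $E^+$. The representation obtained over $E$ is $\Pi_E$, by strong multiplicity one. So (\ref{lgc}) holds at $v$.

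Next suppose that only (H1) and (H2) hold. Condition (H3) becomes true as soon as the completions above $p$ are large enough. This can be achieved by a tower of totally real cyclic extensions of $F^+$ of prime degree. The first step may be replaced by any other with the same completions above $p$, without changing the length of the tower. These first steps form a family as in Lemma \ref{descent}, and we conclude by induction on the length.

If only (H1) holds, apply Lemma \ref{descent} to the fields $FE^+$, where $E^+/F^+$ is totally real and quadratic, with the same completions as $F$ at the finitely many places violating (H2).

In general, apply it to the fields $FF_0$, where $F_0$ is imaginary quadratic and split at $p$. Over such a field, a twist of $\rho$ by an algebraic character has the multiplier required in (H1); see [BLGGT, Lemma A.2.5]. $\square$

\subsection{Potential automorphy}

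Let $\tilde F$ be the normal closure of $F$ over $\Q$.

\begin{thm}\label{pot}
Let $\rho$ be geometric and totally odd polarized, and satisfy conditions 1 and 2 of Theorem A. Suppose that $p\geq2(n+1)$, that $\zeta_p\notin\tilde F$, and that $\bar\rho$ is decomposed generic and irreducible on $\Gamma_{\tilde F(\zeta_p)}$. Then there is a CM field $F'\supset F$, Galois over $\Q$, such that $\rho|_{\Gamma_{F''}}$ is automorphic for every intermediate field $F''$ with $F'/F''$ solvable. One $F'$ serves for finitely many $\rho$, with possibly different $p$ and $n$.
\end{thm}

\noindent $Proof$. Let $F^{\mathrm{av}}$ be the normal closure of the compositum of the fields cut out by the $\bar\rho$ and the $\zeta_p$. Choose an imaginary quadratic field $F_0\not\subset F^{\mathrm{av}}$. By [BLGGT, Proposition 3.3.1], each $\bar\rho$ becomes ordinarily automorphic over a CM extension $F'$ of $\tilde FF_0$, which is Galois over $F_0$, and linearly disjoint from $F^{\mathrm{av}}F_0$. Being CM, $F'$ is then Galois over $\Q$, and $F'\cap F^{\mathrm{av}}=\tilde F$.

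Whether a prime $\ell$ is generic depends only on its Frobenius class in $\Gal(F^{\mathrm{av}}/\tilde F)$. So by Cebotarev there are generic primes which split completely in $F'$. Now Theorem A applies over each $F''$, with $F_1=F'$. $\square$

\medskip

\noindent {\it Proof of Theorem B.} For large $p$, the representation $r_\lambda$ is in the Fontaine-Laffaille range, and $\zeta_p\notin\tilde F$. We check the two residual conditions in Theorem \ref{pot}.

Apply Larsen's theorem, in the form of [BLGGT, Lemma 5.2.1 and Proposition 5.2.2], to the sum over all $\lambda|p$ of all the conjugates of $r_\lambda|_{\Gamma_{\tilde F}}$. It gives the following, for $p$ in a set of density one. The image of $\Gamma_{\tilde F}$ has a subgroup of bounded index of the form $H\cdot Z$. Here $Z$ is central in the connected monodromy group, and $H$ is the image of a hyperspecial subgroup of the simply connected cover of its derived group. Moreover, each irreducible constituent for the connected monodromy group has absolutely irreducible reduction on $H$.

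Take a large $p$ in this set, with some $r_\lambda$ strongly irreducible. As $H$ is topologically perfect, it lies in the image of $\Gamma_{\tilde F(\zeta_p)}$. So $\bar r_\lambda$ is irreducible on that group.

Choose $g\in\Gamma_{\tilde F}$ such that $\bar\epsilon(g)$ generates $\F_p^*$. A bounded power of $g$ maps into $H\cdot Z$. Multiplying it by an element of $\Gamma_{\tilde F(\zeta_p)}$, we obtain $g'$ which maps into $Z$, and has $\bar\epsilon(g')\neq1$. Then $g'$ is scalar on each conjugate of $r_\lambda$. Any prime with the same Frobenius class as $g'$, in the relevant finite quotient, shows that $\bar r_\lambda$ is decomposed generic.

Thus Theorem \ref{pot} applies. By Brauer's theorem for $\Gal(F'/F)$, the partial $L$-function of $\mathcal R$ is a product of integral powers of partial $L$-functions of cuspidal representations over the fields $F''$. $\square$

\subsection{Siegel modular forms and abelian varieties}

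\noindent {\it Proof of Theorem C.} The representation $\rho=\rho_{\pi,\iota}$ is symplectic with odd multiplier. By Weiss [Wei], for $p$ in a set of density one, it is crystalline, and the image of $\bar\rho$ contains $\Sp_4(\F_p)$. Its Hodge-Tate weights are $0,0,k-1,k-1$ up to a shift. We take $p$ large, so that it is in the Fontaine-Laffaille range.

The residual image shows that $\rho$ is neither induced nor a tensor product, and its weights show that it is not a twist of an Artin representation. So it is strongly irreducible, by Clifford theory. Since $\Sp_4(\F_p)$ is perfect, it lies in $\bar\rho(\Gamma_{\Q(\zeta_p)})$. An element of it with distinct eigenvalues shows that $\bar\rho$ is decomposed generic.

By Theorem \ref{pot}, $\rho$ is automorphic over some $F'$. Call a Frobenius semisimple Weil-Deligne representation $\phi$ generic if $\Hom(\phi,\phi(1))=0$. The local parameters of cuspidal representations of $\GL_n$ are generic. So $\WD(\rho|_{W_{\Q_\ell}})^{F-ss}$ becomes generic over a finite extension, and hence is generic.

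The parameter of $\pi_\ell$ is generic too, since $\pi$ has a strong cuspidal transfer to $\GL_4$ [GTa]. The two sides have the same semisimplification [Mok1]. A generic Weil-Deligne representation is determined by its semisimplification, since its monodromy lies in the open orbit. (The passage from potential automorphy to genericity is the one used by Allen and Newton [AN].) $\square$

\medskip

\noindent {\it Proof of Corollary D.} In part 1, the $\lambda$-adic parts of $H^1(A)$ form a four-dimensional compatible system. It is symplectic with multiplier $\epsilon^{-1}$, it has weights $0,0,1,1$, and it is strongly irreducible by Faltings' theorem. The proof of Theorem B lets us apply Theorem \ref{pot} to all $\lambda$ above two primes of good reduction at once. The resulting cuspidal representations then match the local factors at every finite place. At infinity they are determined by their infinitesimal character and Clozel's purity lemma, as the motivic weight is odd. The functional equation now follows from Brauer's theorem.

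In part 2, the derived monodromy group of $\rho_f\oplus\rho_g$ is $\mathrm{SL}_2\times\mathrm{SL}_2$, so $\Sym^m\rho_f\otimes\rho_g$ is strongly irreducible. Its weights are the union of two arithmetic progressions, so it is weakly regular. Tensor products and symmetric powers of totally odd polarized representations are again such. We apply Theorem B to both pairs at once, and combine Brauer's theorem with Rankin-Selberg theory.

In part 3, the monodromy group contains $\Sp_4$ for a density one set of $p$, by [Wei]. So the symmetric powers are strongly irreducible. Put $\alpha=k_1+k_2-3$ and $\beta=k_1-k_2+1$, so that $\alpha>\beta>0$. After centering and doubling, the weights of $\rho_\pi$ are $\pm\alpha$ and $\pm\beta$. Those of $\Sym^2\rho_\pi$ are
$$
\pm2\alpha,\quad\pm2\beta,\quad\pm\alpha\pm\beta,\quad0,\quad0,
$$
and none occurs three times. Those of $\Sym^3\rho_\pi$ are $\pm3\alpha$, $\pm3\beta$, $\pm2\alpha\pm\beta$ and $\pm\alpha\pm2\beta$, together with $\pm\alpha$ and $\pm\beta$ twice each. One of these occurs three times only if $\alpha=3\beta$, that is, $k_1=2k_2-3$. $\square$

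\begin{thebibliography}{CEGGPS}
\small
\bibitem[AC]{AC} J. Arthur, L. Clozel, {\it Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Studies 120 (1989).
\bibitem[ACC]{ACC} P. Allen et al., {\it Potential automorphy over CM fields}, Ann. of Math. 197 (2023).
\bibitem[AGIKMS]{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez, S. W. Shin, {\it Local intertwining relations and co-tempered A-packets of classical groups}, preprint.
\bibitem[AN]{AN} P. Allen, J. Newton, {\it Monodromy for some rank two Galois representations over CM fields}, Doc. Math. 25 (2020).
\bibitem[BCGP1]{BCGP1} G. Boxer, F. Calegari, T. Gee, V. Pilloni, {\it Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).
\bibitem[BCGP2]{BCGP2} G. Boxer, F. Calegari, T. Gee, V. Pilloni, {\it Modularity theorems for abelian surfaces}, arXiv:2502.20645.
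\bibitem[BG]{BG} J. Bernstein, S. Gelfand, {\it Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
\bibitem[BHS1]{BHS1} C. Breuil, E. Hellmann, B. Schraen, {\it Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).
\bibitem[BHS2]{BHS2} C. Breuil, E. Hellmann, B. Schraen, {\it Smoothness and classicality on eigenvarieties}, Invent. Math. 209 (2017).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, {\it Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BP]{BP} G. Boxer, V. Pilloni, {\it Higher Coleman theory}, arXiv:2110.10251.
\bibitem[BT]{BT} K. Buzzard, R. Taylor, {\it Companion forms and weight one forms}, Ann. of Math. 149 (1999).
\bibitem[Car]{Car} A. Caraiani, {\it Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012); {\it Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).
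\bibitem[CEGGPS]{CEGGPS} A. Caraiani, M. Emerton, T. Gee, D. Geraghty, V. Pa\v sk\=unas, S. W. Shin, {\it Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, {\it Modularity lifting beyond the Taylor-Wiles method}, Invent. Math. 211 (2018).
\bibitem[Ch]{Ch} G. Chenevier, {\it Une correspondance de Jacquet-Langlands $p$-adique}, Duke Math. J. 126 (2005).
\bibitem[Eis]{Eis} D. Eisenbud, {\it Homological algebra on a complete intersection, with an application to group representations}, Trans. AMS 260 (1980).
\bibitem[Em]{Em} M. Emerton, {\it Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'ENS 39 (2006).
\bibitem[FP]{FP} N. Fakhruddin, V. Pilloni, {\it Hecke operators and the coherent cohomology of Shimura varieties}, arXiv:1910.03790.
\bibitem[Fr]{Fr} J. Franke, {\it Harmonic analysis in weighted $L_2$-spaces}, Ann. Sci. \'ENS 31 (1998).
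\bibitem[GTa]{GTa} T. Gee, O. Ta\"ibi, {\it Arthur's multiplicity formula for $\GSp_4$ and restriction to $\Sp_4$}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[HD]{HD} C. Halleck-Dub\'e, {\it The weighted fundamental lemma for non-split groups}, arXiv:2611.26750.
\bibitem[HHS]{HHS} E. Hellmann, V. Hernandez, B. Schraen, {\it Patching and multiplicities of $p$-adic eigenforms}, preprint (2024).
\bibitem[HLTT]{HLTT} M. Harris, K.-W. Lan, R. Taylor, J. Thorne, {\it On the rigid cohomology of certain Shimura varieties}, Res. Math. Sci. 3 (2016).
\bibitem[Hum]{Hum} J. Humphreys, {\it Representations of semisimple Lie algebras in the BGG category $\OO$}, AMS (2008).
\bibitem[Ji]{Ji} Y. Jiang, {\it Classicality for Hilbert modular forms}, arXiv:2605.18426.
\bibitem[JP]{JP} Y. Jiang, L. Pan, {\it Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.
\bibitem[Kis]{Kis} M. Kisin, {\it Potentially semi-stable deformation rings}, J. AMS 21 (2008).
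\bibitem[KPX]{KPX} K. Kedlaya, J. Pottharst, L. Xiao, {\it Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. AMS 27 (2014).
\bibitem[Mok1]{Mok1} C. P. Mok, {\it Galois representations attached to automorphic forms on $\GL_2$ over CM fields}, Compos. Math. 150 (2014).
\bibitem[Mok2]{Mok2} C. P. Mok, {\it Endoscopic classification of representations of quasi-split unitary groups}, Mem. AMS 235 (2015).
\bibitem[Nek]{Nek} J. Nekov\'a\v r, {\it Eichler-Shimura relations and semisimplicity of \'etale cohomology of quaternionic Shimura varieties}, Ann. Sci. \'ENS 51 (2018).
\bibitem[NT]{NT} J. Newton, J. Thorne, {\it Torsion Galois representations over CM fields and Hecke algebras in the derived category}, Forum Math. Sigma 4 (2016).
\bibitem[Pan]{Pan} L. Pan, {\it On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem[Ram]{Ram} D. Ramakrishnan, {\it Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).
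\bibitem[RC]{RC} J. E. Rodr\'iguez Camargo, {\it Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[RSZ]{RSZ} M. Rapoport, B. Smithling, W. Zhang, {\it On Shimura varieties for unitary groups}, Pure Appl. Math. Q. 17 (2021).
\bibitem[Sch]{Sch} P. Scholze, {\it On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Sho]{Sho} J. Shotton, {\it The Breuil-M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).
\bibitem[Soe]{Soe} W. Soergel, {\it Kategorie $\OO$, perverse Garben und Moduln \"uber den Koinvarianten zur Weylgruppe}, J. AMS 3 (1990).
\bibitem[Sor]{Sor} C. M. Sorensen, {\it On Galois representations and Hilbert-Siegel modular forms}, arXiv preprint (2008).
\bibitem[Su]{Su} J. Su, {\it Coherent cohomology of Shimura varieties and automorphic forms}, preprint (2018).
\bibitem[Wei]{Wei} A. Weiss, {\it On the images of Galois representations attached to low weight Siegel modular forms}, J. London Math. Soc. 106 (2022).
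\bibitem[Wu1]{Wu1} Zhixiang Wu, {\it Local models for the trianguline variety and partially classical families}, Ann. Sci. \'ENS 57 (2024).
\bibitem[Wu2]{Wu2} Zhiyou Wu, {\it $S=T$ for Shimura varieties and moduli spaces of $p$-adic shtukas}, preprint (2021).
\bibitem[YZ]{YZ} X. Yang, X. Zhu, {\it On the generic part of the cohomology of Shimura varieties of abelian type}, arXiv:2505.04329.
\end{thebibliography}

\end{document}
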